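\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm,a4,cite}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Th]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\curlop}{\nabla\times}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}

\begin{document}
\title{Nonlinear time-harmonic Maxwell equations in a focusing Kerr medium: outgoing fields of arbitrary power}
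\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the equation
\[
\curlop\curlop E-\big(\eps(x)+i\si(x)\big)E=\alpha|E|^2E+\beta(E\cdot E)\bar E+iJ\qquad\text{in }\R^3,
\]
with $0\le\beta<\alpha$, without any smallness or symmetry assumption. It governs the electric field generated by a compactly supported current $J$ in a self-focusing Kerr medium. The permittivity $\eps$ may be anisotropic and inhomogeneous in a bounded region. If the conductivity $\si$ is positive, every Lipschitz current admits a solution of finite energy. All such solutions obey a Morrey--Campanato estimate at the level of $H^1$. For generators of bounded available power this estimate is uniform as the absorption is removed, so there is no collapse at any power. In a medium which is lossless outside the generator we obtain a solution that contains no incoming wave. Its energy can concentrate into self-trapped beams along finitely many directions at most. The main tool is a monotonicity theorem for stress tensors which are positive only where the energy is small.
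\end{abstract}

{\bf MSC 2020:} Primary: 35Q61; Secondary: 35B45, 35P25, 78A60

{\bf Key words:} time-harmonic Maxwell equations; Kerr effect; self-focusing; large data; limiting absorption; radiation condition

\section{Introduction}

We study monochromatic light in a nonlinear medium that fills the whole space and is driven by a current $\mathcal J$. The fields satisfy
\[
\curlop\mathcal E=-\partial_t\mathcal H,\qquad
\curlop\mathcal H=\partial_t(\eps\mathcal E+\mathcal P_{NL})+\si\mathcal E+\mathcal J,
\]
where $\eps$ is the permittivity tensor, $\si\ge0$ the conductivity and $\mathcal P_{NL}$ the nonlinear polarization. Units are chosen so that the frequency, the permeability and the permittivity at infinity equal $1$. Write $\mathcal E=\Re\{E(x)e^{-it}\}$, and similarly for the other fields. If the third harmonic is neglected, then $H=-i\curlop E$ and
\begin{equation}\label{eq:main}
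\curlop\curlop E-V(x)E=f(E)+iJ\qquad\text{in }\R^3,\qquad V=\eps+i\si.
\end{equation}
In an isotropic Kerr material (see Boyd \cite{Boyd})
\begin{equation}\label{eq:kerr}
f(E)=\alpha|E|^2E+\beta(E\cdot E)\bar E=\partial_EF(E),\qquad F(E)=\frac\alpha4|E|^4+\frac\beta4|E\cdot E|^2 .
\end{equation}

Our aim is to find outgoing solutions $E:\R^3\to\C^3$ of \eqref{eq:main} for currents of any size. Behind this lies an old question of nonlinear optics. The paraxial approximation of \eqref{eq:main} is the focusing cubic Schr\"odinger equation in the plane, and above a critical power it predicts that beams collapse (Kelley \cite{Kelley}). Does the parent equation remain solvable at such powers? Baruch, Fibich and Tsynkov \cite{BFT} described this in 2009 as open for over forty years, already for the scalar nonlinear Helmholtz equation. Numerical evidence is given in \cite{BFT} and, with linear damping, in \cite{FIT}.

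There are several obstacles. Absorption and radiation destroy the variational structure. The linear part has a kernel of infinite dimension in its leading term, so the equation is quasilinear on gradient fields. Conservation of power controls only the $L^2$-norm of $E$, and even this is lost with the absorption. Finally, the Morawetz method, which yields uniform bounds for linear equations (Perthame and Vega \cite{PV}), produces a quartic term of the wrong sign.

The existence theory for nonlinear curl-curl equations without symmetry was started by Bartsch and Mederski \cite{BM1,BM2}, who found ground and bound states in perfectly conducting cavities. The anisotropic theory in \cite{BM2} is the starting point of the present paper; see also the survey \cite{BMS}. On $\R^3$ there are variational results for cylindrically symmetric media \cite{BDPR} and for a permittivity that vanishes at infinity or identically \cite{Med,MSS}. For constant positive permittivity Mandel obtained solutions by perturbation \cite{Man1} and by dual variational methods \cite{Man2}. Self-trapped beams are studied in \cite{Stuart,MR}. None of these works prescribes a source. Kerr media driven by small boundary data are treated in \cite{AZ}.

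For the scalar equation $-\Delta u-u=Q(x)|u|^{p-2}u$, scattering solutions with small data are due to Guti\'errez \cite{Gut} and Gell-Redman et al.\ \cite{GHSZ}. The closest result for large data known to us is by Chen, Ev\'equoz and Weth \cite{CEW}. They solve the scattering problem for certain linearly bounded nonlinearities, and for defocusing powers with a support of restricted diameter. In the focusing case they obtain an unbounded branch, which for lack of a priori bounds may fail to reach the given data.

We prove such bounds, and existence, for the focusing Kerr law in the full Maxwell system. The proof has three steps. First, concentration can only occur along curves, which cost a fixed amount of $L^2$-norm per unit length. This bounds the field on the scale of the absorption length. Second, we carry the bound down through arbitrarily many scales. We follow the force transmitted across a plane, and we rotate the plane whenever it meets a concentration of energy. Each rotation gains a fixed amount, which pays for the errors. Third, the directions in which energy concentrates at some scale form a null set, and this gives the radiation condition.

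\section{Statement of results}

We write $u\cdot v$ for the bilinear product on $\C^3$, $\langle u,v\rangle=\Re(u\cdot\bar v)$, $\hat x=x/|x|$, $B_r=B_r(0)$, and $|\cdot|_q$ for the $L^q$-norm. The hypotheses involve a constant $\La\ge1$, which may be arbitrarily large.
\begin{itemize}
\item[(F)] $f$ is given by \eqref{eq:kerr} with $0\le\beta<\alpha$.
\item[(L1)] $\eps:\R^3\to\R^{3\times3}$ is symmetric with $\eps\ge\La^{-1}\id$. The functions $\eps$, $\si:\R^3\to\R$ and $J:\R^3\to\C^3$ have $W^{1,\infty}$-norm at most $\La$.
\item[(L2)] There is $\de\ge0$ such that $\si\ge\de$ in $\R^3$, and $\eps=\id$, $\si=\de$, $J=0$ in $\Om:=\{|x|>\La\}$.
\item[(J)] $\int|J|^2\si^{-1}\,dx\le\La$, where $0/0:=0$.
\end{itemize}
Condition (F) includes the usual model $\beta=0$ and the electronic Kerr effect $\beta=\alpha/2$. If $\de>0$ then (J) holds for every compactly supported Lipschitz current, after increasing $\La$. If $\de=0$ it says that the generator has an internal resistance, so that the power it can supply is finite. It holds, for example, whenever $J=\si E_0$ with a Lipschitz impressed field $E_0$ of any size.

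A \emph{solution} is a field $E\in L^4_{loc}$ with $H:=-i\curlop E\in L^2_{loc}$ which satisfies \eqref{eq:main} in the sense of distributions. We set
\[
W:=|E|^2+4F(E)+|H|^2,\qquad W(S):=\int_SW\,dx,
\]
and say that $E$ has \emph{finite energy} if $W(\R^3)<\infty$. Our first result concerns absorbing media.

\begin{Th}\label{thm:abs}
Suppose (F), (L1), (L2), (J) hold with $\de>0$.

a) Equation \eqref{eq:main} has a solution with $E,H\in H^1(\R^3,\C^3)$.

b) Every solution of finite energy satisfies
\begin{equation}\label{eq:MC}
\sup_{y\in\R^3,\ r\ge1}\ \frac1r\int_{B_r(y)}\Big(W+(1+|E|^2)|\nabla E|^2+|\nabla H|^2\Big)dx\le C,
\end{equation}
where $C$ depends only on $\alpha,\beta,\La$, and in particular not on $\de$.
\end{Th}

The growth in $r$ in \eqref{eq:MC} is that of a spherical wave. For a lossless medium we need a radiation condition. A self-trapped beam has a wave number larger than $1$, so the Silver--M\"uller condition in norm would exclude it. We use a weak form. A solution satisfying \eqref{eq:MC} is called \emph{outgoing} if
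\begin{equation}\label{eq:RC}
Re^{iR|x|}\big(E(Rx),H(Rx)\big)\rightharpoonup0\qquad\text{weakly in }L^2_{loc}(\R^3)\text{ as }R\to\infty .
\end{equation}
The fields in \eqref{eq:RC} are bounded in $L^2_{loc}$ by \eqref{eq:MC}. If $(E,H)$ behaves like $|x|^{-1}\big(a_+(\hat x)e^{i|x|}+a_-(\hat x)e^{-i|x|}\big)$, they converge weakly to $a_-(\hat x)/|x|$. Thus \eqref{eq:RC} states that the incoming amplitude vanishes. Our main result is the following.

\begin{Th}\label{thm:lossless}
Suppose (F), (L1), (L2), (J) hold with $\de=0$.

a) Equation \eqref{eq:main} has an outgoing solution satisfying \eqref{eq:MC}. More precisely, let $\de_n\downarrow0$, and let $E_n$ be any solutions of finite energy for the conductivities $\si+\de_n$. Then a subsequence converges weakly in $H^1_{loc}$ to such a solution.

b) For every solution satisfying \eqref{eq:MC} there is a finite set $Z\subset S^2$ such that
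\begin{equation}\label{eq:beams}
\sup_{R\ge1}\int_{R<|x|<2R,\ \hat x\in\Gamma}|E|^4\,dx<\infty\qquad\text{for every compact }\Gamma\subset S^2\setminus Z .
\end{equation}
The cardinality of $Z$ is bounded in terms of $\alpha,\beta,\La$ and the constant in \eqref{eq:MC}.
\end{Th}

Along a self-trapped beam the integral in \eqref{eq:beams} grows linearly in $R$. Hence $Z$ contains the directions of all beams.

\begin{Rem}
The constant in \eqref{eq:MC} comes from a compactness argument and is not explicit. We make no claim about uniqueness, or about whether beams actually occur for a given current. Lossless generators, for which (J) fails, are not covered. Neither are interfaces between a Kerr medium and a linear one, as in the slab geometry of \cite{BFT}.
\end{Rem}

\section{Preliminaries}\label{sec:prelim}

In this section $E$ is any solution and $\de\ge0$. Except in Section~\ref{sec:mono}, constants may depend on $\alpha,\beta,\La$; further dependence is indicated. For a ball $B$ we put $\kappa(B)=0$ if $B\subset\Om$, and $\kappa(B)=1$ otherwise. Since $\langle f'(u)v,v\rangle\ge(\alpha-\beta)|u|^2|v|^2$, we have
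\begin{equation}\label{eq:mon}
\begin{aligned}
\langle f(u)-f(v),u-v\rangle&\ge c(|u|^2+|v|^2)|u-v|^2,\\
|f(u)-f(v)|&\le C(|u|^2+|v|^2)|u-v| .
\end{aligned}
\end{equation}

\begin{Lem}\label{lem:reg}
Let $0<\ell\le1$ and $X:=\ell W(B_{3\ell}(y))+\kappa(B_{3\ell}(y))\le K$. Then
\begin{gather}
\ell^3\int_{B_\ell(y)}(1+|E|^2)|\nabla E|^2+|\nabla H|^2\le C_KX,\label{eq:reg1}\\
\ell W(B_\ell(y))\le C_KX^{1/2}\Big(\ell^{-1}\int_{B_{3\ell}(y)}|E|^2\Big)^{1/2}.\label{eq:reg2}
\end{gather}
\end{Lem}

\begin{proof}
Replace $E,H,V,J$ by $\ell E,\ell^2H,V,J$ evaluated at $y+\ell x$. Then
\[
\curlop E=iH,\qquad\curlop H=-i\big(\ell^2VE+f(E)\big)+\ell^3J,
\]
and $\int_{B_3}\ell^2|E|^2+|E|^4+|H|^2\le CX$. In this proof constants depend on $K$, and norms are taken over balls between $B_2$ and $B_3$ which shrink from one estimate to the next. The Helmholtz decomposition of a cut-off of $E$ gives locally $E=v+\nabla\phi$, with $|\nabla\phi|_q\le C|E|_q$ and $|\nabla v|_q\le C(|H|_q+|E|_q)$ for $2\le q\le4$.

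Let $\Delta_hu=u(\cdot+h)-u$ and $w_h=\ell^2+|E|^2+|E(\cdot+h)|^2$. The field $\Delta_h(\ell^2VE+f(E)+i\ell^3J)$ is divergence-free. We test it with
\[
\nabla(\zeta^2\Delta_h\phi)=\zeta^2(\Delta_hE-\Delta_hv)+2\zeta\,\Delta_h\phi\,\nabla\zeta,
\]
where $\zeta$ is a cut-off function. By \eqref{eq:mon}, (L1) and Young's inequality,
\begin{equation}\label{eq:dq}
\begin{aligned}
\int\zeta^2w_h|\Delta_hE|^2&\le C\int_{\supp\zeta}w_h\big(|\Delta_hv|^2+|\Delta_h\phi|^2\big)+|\ell(\Delta_hV)E|^2+|\ell^2\Delta_hJ|^2\\
&\le C|h|^2X+CX^{1/2}|\Delta_hv|_4^2 .
\end{aligned}
\end{equation}

Since $\dv H=0$ and $|\curlop H|_{4/3}\le CX^{1/2}$, we have $|H|_{12/5}\le CX^{1/2}$. Hence $|\nabla v|_{12/5}\le CX^{1/4}$, and interpolation between $L^{12/5}$ and $L^{12}$ gives $|\Delta_hv|_4\le C|h|^{1/2}X^{1/4}$. Now \eqref{eq:dq} bounds $|E|^2$ by $CX^{1/2}$ in the Besov space $B^{1/2}_{2,\infty}$, which embeds locally in $L^q$ for $q<3$. So $|E|_{36/7}\le CX^{1/4}$ and $|\curlop H|_{12/7}\le CX^{1/2}$. This yields $|H|_4\le CX^{1/2}$.

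We repeat the decomposition on a smaller ball, now with $|\nabla v|_4\le CX^{1/4}$. Then \eqref{eq:dq} gives $\int(\ell^2+|E|^2)|\nabla E|^2\le CX$. Consequently $|E|_{12}\le CX^{1/4}$ and $\|H\|_{H^1}\le CX^{1/2}$, which proves \eqref{eq:reg1}. Finally, each of the quantities
\[
\ell^2|E|_2^2,\qquad|E|_4^4\le|E|_6^3|E|_2,\qquad\int\zeta|H|^2=\int\langle-iE,\curlop(\zeta H)\rangle
\]
is at most $CX^{1/2}|E|_2$. This is \eqref{eq:reg2}.
\end{proof}

\begin{Lem}\label{lem:cube}
Let $Q$ be a unit cube, $Q^*$ the concentric ball of radius $4$, and $X=W(Q^*)+\kappa(Q^*)$. For every $\eta>0$,
\[
\int_Q|E|(|H|+|\nabla E|)\le\min\Big\{C(1+X^{3/4}),\ \eta X+C_\eta\int_Q|E|^2\Big\}.
\]
\end{Lem}

\begin{proof}
H\"older's inequality gives $\int_Q|E||H|\le CX^{3/4}$. Call a dyadic subcube with side $\ell$ and centre $y$ good if $\ell W(B_{3\ell}(y))\le1$. On a good cube $\int|E||\nabla E|\le C$ by \eqref{eq:reg1}. At most $\min\{\ell^{-3},C\ell X\}$ cubes of side $\ell$ are not good, hence at most $CX^{3/4}$ in all. So $Q$ is a union of at most $1+CX^{3/4}$ good cubes, and the first bound follows. It implies the second if $X$ exceeds some $K=K(\eta)$. For $X\le K$ the integral is at most $C_KX^{1/2}\|E\|_{L^2(Q)}$, by \eqref{eq:reg1} with $\ell=1$.
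\end{proof}

Next we collect the conservation laws. Put $D=E+f(E)$ and $I=J+\si E-i(\eps-\id)E$, so that $\curlop H=-iD+I$, and $I=\de E$ in $\Om$. We have $E\cdot\bar D=|E|^2+4F(E)$ and
\begin{equation}\label{eq:poynting}
\dv(E\times\bar H)=i\big(|H|^2-E\cdot\bar D\big)-E\cdot\bar I .
\end{equation}
For a solution of finite energy the real part gives $\int\si|E|^2=-\int\langle J,E\rangle$. By (J),
\begin{equation}\label{eq:power}
\de\int|E|^2\le\int\si|E|^2\le\La .
\end{equation}
The stress tensor
\[
T:=\Big(\tfrac12|E|^2+F(E)+\tfrac12|H|^2\Big)\id-\Re\big(E\otimes\bar D+H\otimes\bar H\big)
\]
is symmetric by \eqref{eq:kerr} and satisfies $|T|\le CW$. It lies in $W^{1,1}_{loc}$ by Lemma~\ref{lem:reg}, and
\[
G:=\dv T=\Re\big(\bar D\times\curlop E+\bar H\times\curlop H-E\dv\bar D\big)=\Re\big(\bar H\times I-iE\dv\bar I\big).
\]
In $\Om$ this gives $|G|\le C\de|E|(|H|+|\nabla E|)$. Summing Lemma~\ref{lem:cube} over cubes we obtain, with $B'=B_{r+5}(y)$,
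\begin{equation}\label{eq:force}
\int_{B_r(y)\cap\Om}|G|\le\de\Big(\eta W(B')+\eta\kappa(B')+C_\eta\int_{B'}|E|^2\Big).
\end{equation}
With $\eta=1$ the right side is at most $C\de(W(B')+\kappa(B'))$. The same lemma shows that
\begin{equation}\label{eq:inner}
\int_{B_\La}|G|+|E||I|\le C\big(1+W(B_{\La+5})^{3/4}\big).
\end{equation}
Since $\tr T=\frac12|E|^2-F(E)+\frac12|H|^2$, we have $W\le8\tr T+3(E\cdot\bar D-|H|^2)$. The imaginary part of \eqref{eq:poynting} therefore gives
\begin{equation}\label{eq:trace}
\int\zeta W\le8\int\zeta\tr T+\frac32\int|\nabla\zeta|W+3\int_{B_\La}\zeta|E||I|
\end{equation}
for Lipschitz functions $\zeta\ge0$ with compact support.

\begin{Lem}\label{lem:poh}
Let $0\le\zeta\le1$ be a nonincreasing Lipschitz function of $|x-y|$ which vanishes outside $B=B_r(y)$. Assume that $B\subset\Om$, or that $y=0$ and $\zeta=1$ on $B_{\La+5}$. Then, with $n=(x-y)/|x-y|$,
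\[
\int\zeta W\le16\int|\nabla\zeta||x-y|\,T(n,n)+3\int|\nabla\zeta|W+16r\int_{B\cap\Om}|G|+C\kappa(B).
\]
\end{Lem}

\begin{proof}
Testing $\dv T=G$ with the field $(x-y)\zeta$ gives
\[
\int\zeta\tr T=\int|\nabla\zeta||x-y|\,T(n,n)-\int\zeta\,(x-y)\cdot G .
\]
Insert this in \eqref{eq:trace}. By \eqref{eq:inner} the terms over $B_\La$ are at most $\frac12\int\zeta W+C\kappa(B)$.
\end{proof}

\section{Monotonicity for indefinite stress tensors}\label{sec:mono}

This section does not use the equation. Let $W\ge0$, a symmetric matrix field $T$ and $G=\dv T$ be locally integrable on an open set $U\subset\R^3$. A ball $B_r(y)$ is called \emph{light} if $W(B_r(y))\le r$. We assume, with constants $C_0$ and $r_0\le\infty$:
\begin{itemize}
\item[(T1)] $|T|\le C_0W$.
\item[(T2)] $\int\zeta W\le8\int\zeta\tr T+2\int|\nabla\zeta|W$ for $0\le\zeta\in\cC_0^\infty(U)$.
\item[(T3)] If $B_r(y)\subset U$ is light and $1\le r\le r_0$, then
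\[
\int b\,T(\xi,\xi)\ge-C_0\big(r^{1/2}+r|\nabla^2b|_\infty^{1/2}\big)\qquad\text{for }\xi\in S^2,\ b\in\cC_0^\infty(B_{r/16}(y),[0,1]).
\]
\end{itemize}
Set $A_j=\{2^{j-3}<|x|<2^{j+4}\}$ and $\ga_j=\int_{A_j}|G|$. Given $\Theta\ge4$, an integer $j$ is \emph{$\Theta$-admissible} if
\[
A_j\subset U,\qquad2^j\le\Theta r_0,\qquad2^{-j}W(A_j)+\ga_j\le\Theta .
\]
Fix a smooth function $a$ with $a=1$ on $[0,\frac12]$, $a'<0$ on $(\frac12,1)$ and $a=0$ on $[1,\infty)$. Put $a_j(x)=a(2^{-j}|x|)$ and
\[
\Phi_j(\xi)=\Phi_j[T](\xi):=\int|x\cdot\xi|\ T:\nabla^2a_j .
\]
Up to a factor and terms in $G$, this is the normal force transmitted across a disc of radius $2^j$ in the plane $\xi^\perp$. For admissible $j$, the function $\Phi_j$ and its Lipschitz constant on $S^2$ are bounded by $CC_0\Theta$. Its mean over $S^2$ is $\frac12\int|x|\,T:\nabla^2a_j$. Testing $\dv T=G$ with $\psi\nabla b-b\nabla\psi$ and with $|x|\nabla a_j$ gives, for smooth $\psi$ and $b\in\cC_0^\infty(U)$,
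\begin{align}
\int\psi\ T:\nabla^2b&=\int b\ T:\nabla^2\psi+\int G\cdot(b\nabla\psi-\psi\nabla b),\label{eq:sym}\\
\int|x|\ T:\nabla^2a_j&=\int|\nabla a_j|\,T(\hat x,\hat x)-\int|x|\,G\cdot\nabla a_j .\label{eq:mean}
\end{align}
These formulas also hold for measures. If $T\ge0$ and $G=0$, then \eqref{eq:sym} shows that $\Phi_j$ is nondecreasing in $j$. The main result of this section extends this fact with an error that does not accumulate over the scales.

\begin{Th}\label{thm:mono}
There is an absolute constant $C_1$ with the following property. For every $\eta>0$ there is $j_*=j_*(C_0,\Theta,\eta)$ such that
\[
\Phi_k\ge\Phi_j-\eta-C_1\sum_{i=j}^k\ga_i\qquad\text{on }S^2
\]
whenever $j_*\le j\le k$ and all integers in $[j,k]$ are $\Theta$-admissible.
\end{Th}

The proof uses convex weights which are linear where the energy concentrates. In this it resembles Graf's construction in many-body scattering \cite{Graf}. Here the weight is found by maximization, guided by the fact that the walls of an optimal Voronoi partition carry no mass \cite{GL}.

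Consider a sequence $(T_n,W_n)$ satisfying (T1)--(T3) with the same $C_0$, and $\Theta$-admissible integers $j_n\to\infty$. Along a subsequence
\[
4^{j_n}T_n(2^{j_n}\cdot),\qquad4^{j_n}W_n(2^{j_n}\cdot),\qquad8^{j_n}G_n(2^{j_n}\cdot)
\]
converge weakly$^*$ on $A_0$ to measures $T$, $\mu$ and $G=\dv T$. We call this a \emph{blow-down}. For $-1\le i\le3$ the functions $\Phi_{j_n+i}[T_n]$ converge uniformly to $\Phi_i[T]$. The tangent measure argument in the next proof is that of Ambrosio and Soner \cite{AS}.

\begin{Lem}\label{lem:pos}
Every blow-down satisfies $\mu\le8\tr T$, and $T$ is positive semidefinite.
\end{Lem}

\begin{proof}
The last term in (T2) vanishes in the limit. Hence $T=M\mu$ with $|M|\le C_0$ and $\tr M\ge1/8$. If $\mu(\bar B_r(y))<r$ for some small $r$, the corresponding balls are light for large $n$, and (T3) gives $T\ge0$ on $B_{r/16}(y)$.

It remains to consider points $y$ with $\mu(\bar B_r(y))\ge r$ for all $r\le s_0=s_0(y)$. Discarding a $\mu$-null set, we may assume that $y$ is a Lebesgue point of $M$ and that $|G|(\bar B_r(y))=O(\mu(\bar B_r(y)))$. Let $r_k$ maximize $s^{-3/2}\mu(\bar B_s(y))$ on $[1/k,s_0]$. The maximum is at least $k^{1/2}$, so $r_k\to0$. A subsequence of $\mu(y+r_k\,\cdot)/\mu(\bar B_{r_k}(y))$ converges to a measure $\nu\ne0$ with $\nu(B_s)\le s^{3/2}$ for $s\ge1$. The rescaled force carries an extra factor $r_k$, so $\dv(M(y)\nu)=0$. Thus $\nu$ is invariant under translations in the range of $M(y)$. The growth bound forces $M(y)$ to have rank at most one. Its trace is positive, so $M(y)\ge0$.
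\end{proof}

We recall two facts about measures $T\ge0$ with $\dv T=0$. They are the standard ones for stationary varifolds \cite{Simon} and follow by testing with radial fields. First, with $n=(x-y)/|x-y|$,
\begin{equation}\label{eq:classical}
\frac{\tr T(B_s(y))}s-\frac{\tr T(B_r(y))}r=\int_{B_s(y)\setminus B_r(y)}\frac{\tr T-T(n,n)}{|x-y|}\ge0\qquad(r<s).
\end{equation}
Second, if $\tr T=T(\hat x,\hat x)$ in $\R^3\setminus\{0\}$, then $T=\om\otimes\om\ ds\,dm(\om)$ in polar coordinates $x=s\om$, for a measure $m\ge0$ on $S^2$. We call such a $T$ a \emph{cone}. Since $\int_0^\infty sa''(s)\,ds=1$, a cone satisfies
\begin{equation}\label{eq:cos}
\Phi_i[T](\xi)=\Phi_m(\xi):=\int_{S^2}|\om\cdot\xi|\,dm(\om)\qquad\text{for all }i .
\end{equation}

\begin{Lem}\label{lem:rigid}
Let $T\ge0$ be a measure on $A_0$ with $\dv T=0$, and let $g\in\cC^2(S^2)$. Suppose that $\xi$ maximizes $\Phi_2-g$ on $S^2$ and that $\Phi_3(\xi)\le\Phi_{-1}(\xi)$. Then $\tr T(B_r(y))=o(r)$ as $r\to0$, for every $y\perp\xi$ with $\frac12\le|y|\le2$.
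\end{Lem}

\begin{proof}
Choose coordinates with $x\cdot\xi=x_1$. Let $\Pi=\xi^\perp$, $\lambda=\tr T$ and $A'=\{\frac14<|x|<8\}$. For continuous $\psi$ define a distribution by $\cL\psi(b)=\int\psi\,T:\nabla^2b$. By \eqref{eq:sym} and mollification, $\cL\psi\ge0$ if $\psi$ is convex, and $\cL\psi=T:\nabla^2\psi$ where $\psi$ is smooth. Since $a_3-a_{-1}>0$ in $A'$, the second hypothesis gives
\begin{equation}\label{eq:free}
\cL|x_1|=0\qquad\text{in }A' .
\end{equation}

\emph{Step 1: the restriction $T_0$ of $T$ to $\Pi$ is divergence-free in $A'$.}
Fix a smooth even function $\psi$ with $\psi(s)=|s|$ for $|s|\ge1$ and $\psi''>0$ on $(-1,1)$, and put
\begin{equation}\label{eq:psih}
\psi_h(x)=h\,\psi(x\cdot\xi/h).
\end{equation}
For $0\le b\in\cC^\infty_0(A')$, \eqref{eq:free} yields
\[
\frac ch\int_{|x_1|\le h}b\,T(\xi,\xi)\le\cL\psi_{2h}(b)=\cL(\psi_{2h}-|x_1|)(b)\le Ch .
\]
Let $X$ be a test field with support $S\subset A'$. We test $\dv T=0$ with $a(|x_1|/h)X$. By the Cauchy--Schwarz inequality the term containing $a'$ is bounded by
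\[
\frac Ch\Big(\int_{S\cap\{|x_1|\le h\}}T(\xi,\xi)\Big)^{1/2}\lambda\big(S\cap\{0<|x_1|\le h\}\big)^{1/2},
\]
which tends to $0$ with $h$. Hence $\int T_0:\nabla X=0$.

\emph{Step 2: $T_0=0$ in $\{\frac13<|x|<3\}$.}
Extend $\Phi_2$ homogeneously to $\R^3$. For a unit vector $v\perp\xi$, maximality gives
\[
2\int\big(h|x\cdot v|-|x_1|\big)_+\,T:\nabla^2a_2=\Phi_2(\xi+hv)+\Phi_2(\xi-hv)-2\Phi_2(\xi)\le Ch^2 .
\]
Divide by $h$, let $h\to0$ and average over $v$. We get $\int|x|\,T_0:\nabla^2a_2\le0$. By Step~1 and \eqref{eq:mean}, $T_0(\hat x,\hat x)=0$ for $2<|x|<4$. Now take a Lipschitz function $\zeta\ge0$, smooth except at $3$, with support in $(\frac14,4)$, which is nondecreasing up to $3$ and has $\zeta'>0$ on $(\frac13,3)$. Testing with $\zeta(|x|)\hat x$ gives
\[
\int\zeta'\,T_0(\hat x,\hat x)+\frac\zeta{|x|}\big(\tr T_0-T_0(\hat x,\hat x)\big)=0 .
\]
Both terms are nonnegative measures, so both vanish, and the claim follows.

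\emph{Step 3.}
By \eqref{eq:classical} the density $d=\lim_{r\to0}\lambda(B_r(y))/r$ exists. Moreover, along a sequence $r\to0$ the measures $r^{-1}T(y+r\,\cdot)$ converge to a cone with $m(S^2)=d$. Equation \eqref{eq:free} passes to this limit, so $\Phi_m(\xi)=0$ and $m$ is carried by $\Pi$.

For $0<h,r<1$ put $\phi=(r^2+|x-y|^2)^{1/2}$ and $\chi=\max\{h\phi,|x_1|\}$. The function $\chi$ is convex. On $B_r(y)\cap\{|x_1|<hr\}$ it equals $h\phi$, and there $\nabla^2\phi\ge cr^{-1}\id$. Fix $0\le b\in\cC_0^\infty(\{\frac13<|x|<3\})$ with $b=1$ near $y$. For small $r$,
\[
\frac{ch}r\,\lambda\big(B_r(y)\cap\{|x_1|<hr\}\big)\le\cL\chi(b)=\cL(\chi-|x_1|)(b)\le Ch\,\lambda\big(\supp b\cap\{|x_1|\le Ch\}\big).
\]
Letting $r\to0$ gives $d\le C\lambda(\supp b\cap\{|x_1|\le Ch\})$. Letting $h\to0$ and using Step~2 gives $d=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mono}]
Constants may depend on $C_0$ and $\Theta$. In Steps 1--3 the integer $i$ is admissible. Put $b_i=a_{i+1}-a_i\ge0$. For $\psi_h$ as in \eqref{eq:psih} with $h\le2^i$, formula \eqref{eq:sym} gives
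\begin{equation}\label{eq:step}
\Phi_{i+1}(\xi)-\Phi_i(\xi)\ge\frac1h\int b_i\,\psi''\Big(\frac{x\cdot\xi}h\Big)T(\xi,\xi)-c_1\ga_i-C2^{-i}h,
\end{equation}
where $c_1$ is an absolute constant.

\emph{Step 1: a single scale.} For every $\tau>0$ and all sufficiently large $i$,
\begin{equation}\label{eq:one}
\Phi_{i+1}\ge\Phi_i-c_1\ga_i-\tau\qquad\text{on }S^2 .
\end{equation}
Otherwise some blow-down satisfies $\Phi_1(\xi)\le\Phi_0(\xi)-c_1|G|(A_0)-\tau$ for some $\xi$. By Lemma~\ref{lem:pos} this contradicts \eqref{eq:step} for the blow-down as $h\to0$.

\emph{Step 2: light planes.} We say that $\xi$ is \emph{$\rho$-light at $i$} if every $y\perp\xi$ with $2^{i-1}\le|y|\le2^{i+1}$ is the centre of a light ball with radius in $[\rho2^i,2^i/\Theta]$. In this case, for large $i$,
\begin{equation}\label{eq:light}
\Phi_{i+1}(\xi)\ge\Phi_i(\xi)-c_1\ga_i-C_\rho2^{-i/4}.
\end{equation}
To see this take $h=2^{3i/4}$. A partition of unity splits $b_i\psi''(x\cdot\xi/h)$ into at most $C_\rho$ bounded nonnegative functions. Each is supported in a ball $B_{\rho2^i/16}(y)$ with $y$ as above, and has second derivatives $O(h^{-2})$. By (T3) the integral in \eqref{eq:step} is at least $-C_\rho2^{i/2}$, and \eqref{eq:light} follows.

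\emph{Step 3: other planes.} Given $g\in\cC^2(S^2)$ there is $\rho>0$ with the following property. If $i\ge1/\rho$ and $\xi$ is not $\rho$-light at $i$, then one of the inequalities
\begin{equation}\label{eq:alt}
\ga_i\ge\rho,\qquad\Phi_{i+3}(\xi)\ge\Phi_{i-1}(\xi)+\rho,\qquad\max_{S^2}(\Phi_{i+2}-g)\ge(\Phi_{i+2}-g)(\xi)+\rho
\end{equation}
holds. Suppose there are counterexamples with $\rho=1/n$ and $\xi_n\to\xi$. Their blow-down satisfies the hypotheses of Lemma~\ref{lem:rigid}. So each point $y$ of the compact set $\xi^\perp\cap\{\frac12\le|y|\le2\}$ has a small radius $r_y\le1/\Theta$ with $\mu(\bar B_{2r_y}(y))<r_y$. Finitely many of the balls $B_{r_y}(y)$ cover this set, and for large $n$ they cover the corresponding set for $\xi_n$. Then $\xi_n$ is $(\min r_y)$-light for large $n$, a contradiction.

\emph{Step 4: iteration.} By the Arzel\`a--Ascoli theorem there is a finite subset of $\cC^2(S^2)$, depending only on $C_0,\Theta,\eta$, which contains a function $g$ with $|g-\Phi_k|\le\eta/4$. Take $\rho$ from Step~3 and $\tau=\min\{\rho/5,\eta/8\}$. Choose $j_*$ so that Steps 1--3 apply for $i\ge j_*$ and $\sum_{i\ge j_*}C_\rho2^{-i/4}\le\tau$. Put $C_1=c_1+1$ and
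\[
\Psi_i=\Phi_i-g+C_1\sum_{l=j}^{i-1}\ga_l .
\]
By \eqref{eq:one}, $\Psi_{i+1}\ge\Psi_i+\ga_i-\tau$. If $j<i\le k-3$ and $\xi$ is not $\rho$-light at $i$, each case of \eqref{eq:alt} therefore gives
\begin{equation}\label{eq:gain}
\max\Psi_{i+3}\ge\Psi_{i-1}(\xi)+\rho-4\tau .
\end{equation}

Start with $l=j$ and let $\xi$ maximize $\Psi_l$. Let $i$ be the first integer in $[l+1,k-3]$ at which $\xi$ is not $\rho$-light. We pass from $l$ to $i-1$ using \eqref{eq:one} for the first step, if there is one, and \eqref{eq:light} for the others. Since $\rho\ge5\tau$, \eqref{eq:gain} gives
\[
\max\Psi_{i+3}\ge\max\Psi_l-\sum_{s=l}^iC_\rho2^{-s/4}.
\]
We then restart with $l=i+3$. When no such $i$ exists, we pass from $l$ to $k$ using \eqref{eq:one} at most three times and \eqref{eq:light} otherwise. Altogether $\max\Psi_k\ge\max\Psi_j-4\tau$. Hence
\[
\Phi_j-\Phi_k\le\max\Psi_j+\frac\eta4\le\max\Psi_k+\frac{3\eta}4\le\eta+C_1\sum_{i=j}^k\ga_i .\qedhere
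\]
\end{proof}

\begin{Cor}\label{cor:morrey}
Let $W$ and $T$ be defined on $B_R$ and satisfy (T1)--(T3) on $U=\{\Theta<|x|<R\}$ with $r_0\ge R/\Theta$. Suppose that $W(B_R)\le\Theta R$, that $\int_U|G|\le\Theta$, and that
\begin{equation}\label{eq:T4}
\int\zeta W\le16\int|\nabla\zeta||x|\,T(\hat x,\hat x)+3\int|\nabla\zeta|W+\Theta r
\end{equation}
whenever $2\Theta<r<R$ and $\zeta$ is a radial nonincreasing Lipschitz function with $\zeta=1$ on $B_{r/2}$ and $\zeta=0$ outside $B_r$. Then $W(B_r)\le C(C_0,\Theta)\,r$ for $1\le r\le R$.
\end{Cor}

\begin{proof}
Let $k$ be the largest integer with $2^{k+4}\le R$. It suffices to find $N$ and $j_*$, depending on $C_0$ and $\Theta$, such that $W(B_{2^j})\le N2^j$ for $j_*\le j\le k+4$. This holds for $j\ge k$ if $N\ge32\Theta$.

Suppose it holds for all integers in $[j,k+4]$, where $j_*<j\le k$. If $j_*$ is large in terms of $N$, then $j,\dots,k$ are $(16N+\Theta)$-admissible, and Theorem~\ref{thm:mono} with $\eta=1$ gives
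\[
\Phi_j\le\Phi_k+1+7C_1\Theta\le C_2 .
\]
Here $C_2$ depends on $C_0$ and $\Theta$ but not on $N$, and the same holds for $C_3$ and $C_4$ below. Averaging over $S^2$ and using \eqref{eq:mean} we get $\int|\nabla a_j|\,T(\hat x,\hat x)\le C_3$. In \eqref{eq:T4} take $r=2^j$ and the function $\zeta$ for which $|x||\nabla\zeta|=c2^j|\nabla a_j|$ with a constant $c\in[\frac12,1]$. Then
\[
W(B_{2^{j-1}})\le C_4\big(2^{j-1}+N\big).
\]
For $N=\max\{32\Theta,2C_4\}$ and $j_*$ large this is at most $N2^{j-1}$, which completes the induction.
\end{proof}

The last lemma of this section is needed for the radiation condition.

\begin{Lem}\label{lem:atoms}
Let $\mathcal M$ be a family of measures $m\ge0$ on $S^2$ with $m(S^2)\le M$. Suppose that the functions $\Phi_m$, $m\in\mathcal M$, are totally ordered. Then the set of all atoms of all members of $\mathcal M$ has area zero.
\end{Lem}

\begin{proof}
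On $\{\om_3\ne0\}$ use the coordinates $z_i=\om_i/\om_3$, $i=1,2$. The functions $h^i_m(s)=\int|\om_i-s\om_3|\,dm$ are convex and are ordered like the $\Phi_m$. The measure $(h^i_m)''$ has mass at most $2M$, and it has an atom at $z_i$ if $\om$ is an atom of $m$.

Fix $N\in\mathbb N$. Let $Y$ be the set of $z\in[-N,N]^2$ for which some $m_z\in\mathcal M$ satisfies $\nu_z^i(\{z_i\})\ge1/N$ for $i=1,2$, where $\nu^i_z=(h^i_{m_z})''$. It suffices to show that $Y$ is a null set. Put $t(z)=\sum_i\int_{-N-1}^{N+1}h^i_{m_z}\,ds$. This is a bounded function, and the ordering gives
\begin{equation}\label{eq:C2}
\Big|\int\phi\,d(\nu^i_z-\nu^i_{z'})\Big|\le|\phi''|_\infty|t(z)-t(z')|\qquad\text{if }\supp\phi\subset[-N-1,N+1].
\end{equation}

Fix $L\ge2$, and let $Y_k$ consist of those $z\in Y$ with
\[
\nu_z^i\big(\{0<|s-z_i|\le1/k\}\big)\le\frac1{4NL},\qquad i=1,2 .
\]
These sets increase to $Y$. Let $z,z'\in Y_k$ and $0<d:=|z_i-z_i'|\le2d_0$, where $d_0=1/(4Lk)$. Take $\phi(s)=(s-z_i)\,a(|s-z_i|/(Ld))$. Then $\phi(z_i)=0$, $|\phi(z'_i)|=d$, $|\phi|\le Ld$ and $|\phi''|\le C/(Ld)$. The left side of \eqref{eq:C2} is at least $d/(2N)$, so
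\begin{equation}\label{eq:holder}
|z_i-z_i'|^2\le CNL^{-1}|t(z)-t(z')| .
\end{equation}

Now consider the points of $Y_k$ for which $t$ lies in a given interval of length $\tau$. If $\tau$ is small in terms of $d_0$ and $N$, then by \eqref{eq:C2} any two such points satisfy $\nu^i_{z'}(\{|s-z_i|<d_0/2\})\ge1/(2N)$. So their $i$-th coordinates contain at most $4MN$ values which are $d_0$-separated, and the points lie in at most $(4MN)^2$ squares of side $2d_0$. By \eqref{eq:holder} they form a set of outer measure at most $C_{M,N}\tau/L$. Summing over the intervals shows that $Y_k$ has outer measure at most $C_{M,N}/L$. Let $k\to\infty$, and then $L\to\infty$.
\end{proof}

\section{Proof of Theorem~\ref{thm:abs}}

We begin with the bound on the scale $1/\de$. We also need it on the torus $\T_L=\R^3/L\Z^3$, where the data are taken from the cube $[-L/2,L/2]^3$. All results of Section~\ref{sec:prelim} hold there.

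\begin{Prop}\label{prop:top}
There are constants $N$ and $C$ with the following property. Let $\de>0$ and $R=N/\de$. Every solution of finite energy on $\R^3$, or on $\T_L$ with $L\ge100R$, satisfies $W(B_R(x))\le CR$ for all $x$.
\end{Prop}

\begin{proof}
Since $\de\le\La$, we may take $N$ so large that $R\ge\La+20$. Let $M=R^{-1}\sup_xW(B_R(x))<\infty$. We may assume $M\ge1$, and we put $\ell=M^{-1/2}$. Given $x_0$, let $(y,s)=(x_0,R)$ if $|x_0|\ge4R$, and $(y,s)=(0,5R)$ otherwise. Then $B_R(x_0)\subset B_s(y)$, and the annulus $\{s<|x-y|<s+R\}$ lies in $\Om$. It contains at least $R/(16\ell)$ disjoint shells of width $8\ell$. By \eqref{eq:power} one of them, say $S$, satisfies
\[
W(S)\le C\ell M=C/\ell,\qquad\int_S|E|^2\le C\ell/N .
\]
Let $S'$ be the middle shell of $S$ of width $\ell$. Cover it by balls $B_\ell(y_i)$ such that the balls $B_{3\ell}(y_i)$ lie in $S$ and have bounded overlap. Lemma~\ref{lem:reg} applies to each of them, with $K$ independent of $N$. Summing \eqref{eq:reg2} with the Cauchy--Schwarz inequality gives $\ell W(S')\le CN^{-1/2}$, that is,
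\[
\ell^{-1}W(S')\le CN^{-1/2}M .
\]
Apply Lemma~\ref{lem:poh} with $\zeta$ decreasing linearly from $1$ to $0$ across $S'$. By \eqref{eq:force}, \eqref{eq:power} and $R\de=N$ we obtain, for $0<\eta\le1$,
\[
R^{-1}W(B_R(x_0))\le CN^{-1/2}M+C\eta NM+C_\eta .
\]
Choose first $N$ and then $\eta$ so that the first two terms add up to at most $M/2$. Taking the supremum over $x_0$ gives $M\le2C_\eta$.
\end{proof}

If $W(B_3(y))\le K$ for all $y$, then integrating \eqref{eq:reg2} with $\ell=1$ over $y$ gives $\int W\le C_K(1+\int W)^{1/2}|E|_2$. Together with \eqref{eq:power} and \eqref{eq:reg1} this yields
\begin{equation}\label{eq:total}
\int W+|\nabla E|^2+|\nabla H|^2\le C_K/\de .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:abs} a)]
We first work on $\T_L$ and eliminate the gradient part, as in \cite{BM1,BM2}, with monotonicity in place of convexity. Write $L^4(\T_L,\C^3)=\mathcal V\oplus\mathcal W$, where $\mathcal V$ consists of the divergence-free fields and $\mathcal W$ of the gradients. The map $P(E)=VE+f(E)$ satisfies $\langle P(E)-P(E'),E-E'\rangle\ge c|E-E'|^4$. By the Browder--Minty theorem, for $t\in[0,1]$ and $v\in\mathcal V$ there is a unique $w(t,v)\in\mathcal W$ with $\dv(P(v+w)+itJ)=0$. The same inequality shows that $w$ is continuous and bounded on bounded sets. Since $W^{2,4/3}$ embeds compactly in $L^4$, the map
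\[
\mathcal K(t,v)=(1-\Delta)^{-1}\big(v+P(v+w(t,v))+itJ\big)
\]
is continuous and compact from $[0,1]\times\mathcal V$ to $\mathcal V$.

If $v=\mathcal K(t,v)$ then $v\in W^{2,4/3}\subset H^1$, and $E=v+w(t,v)$ is a solution with current $tJ$. By Proposition~\ref{prop:top} the fixed points form a bounded set. The map $\mathcal K(0,\cdot)$ is odd, so by Borsuk's theorem the Leray--Schauder degree on a large ball is odd. Hence there is a solution $E_L$ for $t=1$.

By Proposition~\ref{prop:top} and \eqref{eq:total}, $E_L$ and $H_L$ are bounded in $H^1(\T_L)$ uniformly in $L$. As $L\to\infty$ a subsequence converges weakly in $H^1_{loc}$ and strongly in $L^4_{loc}$. The limit is the required solution.
\end{proof}

For part b) we have to verify (T3). We use the norms
\[
[u]_q=\Big(\int\|u\|_{L^2(B_1(x))}^q\,dx\Big)^{1/q},
\]
which satisfy $[u]_4\le C\min\{|u|_2,|u|_4\}$ and $|u|_2+|u|_{4/3}\le C[u]_{4/3}$.

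\begin{Lem}\label{lem:KRS}
Let $s\ge1$, $z=\pm(1+i/s)$, $u\in L^2(\R^3,\C^3)$ and $\curlop u-zu=u_1+u_2$. Then $[u]_4\le C[u_1]_{4/3}+Cs^{1/2}|u_2|_2$.
\end{Lem}

\begin{proof}
The uniform Sobolev inequality of Kenig, Ruiz and Sogge \cite{KRS} states that $(-\Delta-\lambda)^{-1}:L^{4/3}(\R^3)\to L^4(\R^3)$ is bounded uniformly for $\lambda\in\C\setminus[0,\infty)$ with $|\lambda|\ge1$. Let $\mathcal R=(-\Delta-z^2)^{-1}$. From $\frac2s|\mathcal Rv|_2^2=|\Im\int\mathcal Rv\cdot\bar v|$ and duality, $\mathcal R:L^2\to L^4$ has norm at most $Cs^{1/2}$.

Let $\chi$ be a Fourier multiplier with a smooth compactly supported symbol equal to $1$ on $B_3$. Then
\[
\chi u=\mathcal R\,\chi\,\big(\curlop{}+z+z^{-1}\nabla\dv\big)(u_1+u_2),
\]
which gives the bound for $|\chi u|_4$. Outside $B_3$ the symbol of $\curlop{}-z$ has a bounded inverse, so $|u-\chi u|_2\le C|u_1+u_2|_2$.
\end{proof}

In the next two statements $E$ is any solution and $\de\ge0$. We consider balls with
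\begin{equation}\label{eq:small}
B_r(y)\subset\Om,\qquad1\le r\le1/\de,\qquad W(B_r(y))\le\theta r .
\end{equation}

\begin{Lem}\label{lem:ST}
There is $C_0$ such that the following holds for all small $\theta>0$. Assume \eqref{eq:small} and
\begin{equation}\label{eq:allscales}
W(B_s(z))\le\sqrt\theta\,s\qquad\text{for }z\in B_{r/2}(y),\ 1\le s\le r/2 .
\end{equation}
Then $\int_{B_{r/16}(y)}|E|^4\le C_0\theta$, and $T/\theta$ satisfies the inequality in (T3) on this ball.
\end{Lem}

\begin{proof}
For $r\le240$ this follows from $|T|+|E|^4\le CW$. Let $r>240$. For $x\in B_{r/2}(y)$, \eqref{eq:reg1} and the Sobolev inequality give
\begin{equation}\label{eq:L6}
\|E\|^2_{L^6(B_1(x))}\le CW(B_3(x)).
\end{equation}
Put $q(z,s)=\big(\int_{B_s(z)}W(B_1(x))^2dx\big)^{1/4}$. The fields $U_\pm=E\pm iH$ satisfy
\begin{equation}\label{eq:beltrami}
\curlop U_\pm\mp U_\pm=\pm\big(f(E)+i\de E\big)\qquad\text{in }\Om .
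\end{equation}

Let $s\ge4$ and $B_{6s}(z)\subset B_{r/2}(y)$. Both the supremum and the integral of $W(B_3(x))^2$ over $x\in B_{2s}(z)$ are at most $Cq(z,3s)^4$. Take $\zeta$ equal to $1$ on $B_{s+1}(z)$, supported in $B_{3s/2}(z)$, with $|\nabla\zeta|\le C/s$. We apply Lemma~\ref{lem:KRS} to $\zeta U_\pm$ with $u_1=\pm\zeta f(E)$. By \eqref{eq:L6}, $[u_1]_{4/3}\le Cq(z,3s)^3$. Since $\de\le1/s$, the remaining terms satisfy
\[
|u_2|_2\le Cs^{-1}W(B_{2s}(z))^{1/2}\le Cs^{-1/2}\theta^{1/4}.
\]
Estimating the quartic part of $W$ by \eqref{eq:L6} we arrive at
\[
q(z,s)\le C\big(\theta^{1/4}+q(z,3s)^2+q(z,3s)^3\big).
\]
Let $q_*(s)$ be the supremum of $q(z,s)$ over all $z$ with $B_{6s}(z)\subset B_{r/2}(y)$. For such $z$, covering $B_{3s}(z)$ by balls of radius $s/2$ gives $q(z,3s)\le Cq_*(s/2)$. Also $q_*(s)\le C\theta^{1/4}$ for $s\le4$. For small $\theta$, induction gives $q_*(s)\le C\theta^{1/4}$ for all $s\le r/12$. With \eqref{eq:L6} we conclude that
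\begin{equation}\label{eq:46}
\int_{B_{r/16}(y)}|E|^4+|E|^6\le C\theta .
\end{equation}

Now let $b$ be as in (T3). We have
\[
T(\xi,\xi)=\tfrac12\sum_\pm\Big(\tfrac12|U_\pm|^2-|U_\pm\cdot\xi|^2\Big)+O(|E|^4).
\]
Put $u=\sqrt b\,U_\pm$. Write $u=u'+u''$, where the Fourier transform of $u'$ at $p$ is the projection of that of $u$ onto the eigenline of $ip\times{}$ for the eigenvalue $\pm|p|$. This line is spanned by $v_1+iv_2$ with real orthonormal $v_1,v_2$. Hence $\int\frac12|u'|^2-|u'\cdot\xi|^2\ge0$. The other eigenvalues of $ip\times{}$ have distance at least $1$ from $\pm1$. Using $|\nabla\sqrt b|\le|\nabla^2b|_\infty^{1/2}$, \eqref{eq:beltrami} and \eqref{eq:46} we obtain
\[
|u''|_2\le|\curlop u\mp u|_2\le C(\theta r)^{1/2}\big(|\nabla^2b|_\infty^{1/2}+r^{-1}\big)+C\theta^{1/2}.
\]
Since $\int\frac12|u|^2-|u\cdot\xi|^2\ge-C|u|_2|u''|_2$ and $|u|_2\le C(\theta r)^{1/2}$, the inequality in (T3) follows.
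\end{proof}

\begin{Prop}\label{prop:eps}
There is $\theta>0$ such that \eqref{eq:small} implies \eqref{eq:allscales}, and hence the conclusions of Lemma~\ref{lem:ST}. In particular $(T/\theta,W/\theta)$ satisfies (T1)--(T3) on $\Om$ with $r_0=1/\de$.
\end{Prop}

\begin{proof}
Conditions (T1) and (T2) hold for every $\theta$, the latter by \eqref{eq:trace}. The implication is trivial for $r\le\theta^{-1/2}$. Suppose it holds for radii up to some $R\ge\theta^{-1/2}\ge20$, and let \eqref{eq:small} hold with $R<r\le2R$. By Lemma~\ref{lem:ST}, the pair $(T/\theta,W/\theta)$ satisfies (T3) on $\Om$ with $r_0=R$.

For $z\in B_{r/2}(y)$ we have $W(B_{r/4}(z))\le\theta r$, and $\int_{B_{r/4}(z)}|G|\le C\de\theta r\le C\theta$ by \eqref{eq:force}. In view of Lemma~\ref{lem:poh}, Corollary~\ref{cor:morrey} applies to this pair on $B_{r/4}(z)$, with $C_0$ and $\Theta$ independent of $\theta$ and $R$. Thus $W(B_s(z))\le C\theta s$ for $1\le s\le r/4$. For $r/4\le s\le r/2$ the same bound is trivial. If $\theta$ is so small that $C\theta\le\sqrt\theta$, the induction closes.
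\end{proof}

From now on $\theta$ is this number.

\begin{proof}[Proof of Theorem~\ref{thm:abs} b)]
Let $R=N/\de$. By Proposition~\ref{prop:top} and \eqref{eq:force}, $W(B_R)\le CR$ and $\int_{B_R\cap\Om}|G|\le C$. By Proposition~\ref{prop:eps} and Lemma~\ref{lem:poh}, Corollary~\ref{cor:morrey} applies to $(T/\theta,W/\theta)$ on $B_R$ with $\Theta$ independent of $\de$. Hence $W(B_r)\le Cr$ for $1\le r\le R$. By covering, this extends to $r$ up to any fixed multiple of $R$.

Let $y\in\R^3$ and $1\le r\le R$. If $|y|\le4\max\{r,\La+5\}$ then $B_r(y)\subset B_{Cr}$, so $W(B_r(y))\le Cr$. Otherwise put $R'=\min\{R,|y|/4\}\ge r$. Then $B_{R'+5}(y)\subset\Om$, and $W(B_{R'+5}(y))\le CR'$ by Proposition~\ref{prop:top} or by the bound at the origin. Corollary~\ref{cor:morrey} on $B_{R'}(y)$ again gives $W(B_r(y))\le Cr$.

In particular \eqref{eq:total} holds with $K$ independent of $\de$, and this settles the radii $r\ge R$. The derivative terms in \eqref{eq:MC} are bounded by \eqref{eq:reg1}.
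\end{proof}

\section{Proof of Theorem~\ref{thm:lossless}}

Let $E_n$ be as in part a), with $\de_n\le1$; such solutions exist by Theorem~\ref{thm:abs}. They satisfy \eqref{eq:MC} uniformly. So we may assume that $(E_n,H_n)$ converges weakly in $H^1_{loc}$ and strongly in $L^4_{loc}$. The limit $E$ solves \eqref{eq:main} and satisfies \eqref{eq:MC}. It remains to prove \eqref{eq:RC}.

Fix $K\ge2$. We call $\om\in S^2$ \emph{regular} if there is $\rho>0$ such that
\begin{equation}\label{eq:regular}
\int_{B_{\rho R}(R\om)}|E_n|^4\le C_0\theta\qquad\text{for all }n\ge1/\rho\text{ and }1/\rho\le R\le K/\de_n .
\end{equation}
The set $Z_K$ of all other directions is closed.

\begin{Lem}\label{lem:null}
After passing to a subsequence, $Z_K$ has area zero.
\end{Lem}

\begin{proof}
By \eqref{eq:MC} the tensors $T_n^j=\theta^{-1}4^jT_n(2^j\cdot)$, $j\ge0$, lie in a weakly$^*$ compact metrizable set of measures on $\R^3\setminus\{0\}$. Let $l_n$ be the largest integer with $\de_n2^{l_n}\le K$. We pass to a subsequence such that $T_n^{l_n}$ converges and, for every $i$, the sets $\{T_n^j:i\le j\le l_n\}$ converge in the Hausdorff distance. Let $\cS$ be the intersection of the limit sets. It contains every subsequential limit of $T_n^{j_n}$ with $l_n\ge j_n\to\infty$. Conversely, each member of $\cS$ is such a limit along the whole sequence.

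For the pair $(T_n/\theta,W_n/\theta)$ we have $\ga_j\le C\de_n2^j$ by \eqref{eq:force}. For any fixed $i$, all large $j\le l_n+i$ are admissible with a common $\Theta$. So Lemma~\ref{lem:pos} shows that every $T\in\cS$ is positive semidefinite. Put
\[
\Sigma(T)=\Big\{y\ne0:\ \liminf_{r\to0}r^{-1}\tr T(\bar B_r(y))\ge\tfrac18\Big\}.
\]
This set has locally finite length, so its radial projection to $S^2$ has area zero. If $T$ is a cone, the projection consists of atoms of $m$ of mass at least $1/16$.

We claim that each $\om\in Z_K$ lies in the projection of some $\Sigma(T)$ with $T\in\cS$. Indeed, along a subsequence \eqref{eq:regular} fails with $\rho_n\to0$ and $R_n=s_n2^{j_n}\to\infty$, where $s_n\in[1,2]$ and $j_n\le l_n$. We may assume that $s_n\om\to y$ and $T_n^{j_n}\to T$. If $r<1/K$, Proposition~\ref{prop:eps} shows that $W_n(B_{2^{j_n}r}(2^{j_n}y))>\theta2^{j_n}r$ for large $n$. By Lemma~\ref{lem:pos}, $y\in\Sigma(T)$.

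Now we sort the members $T=\lim T_n^{j_n}$ of $\cS$. If $l_n-j_n\not\to\infty$, then $T$ is a dilate of $\lim T_n^{l_n}$. Otherwise $\dv T=0$, and by \eqref{eq:sym} the means $t_i(T)$ of $\Phi_i[T]$ over $S^2$ satisfy
\begin{equation}\label{eq:defect}
t_{i+1}(T)-t_i(T)=\frac12\int(a_{i+1}-a_i)\,\frac{\tr T-T(\hat x,\hat x)}{|x|}\ge0 .
\end{equation}
So either $T$ is a cone, or the interval $(\inf_it_i(T),\sup_it_i(T))$ is not empty.

Let $T$ and $T'$ be two members with $l_n-j_n\to\infty$ and $l_n-j_n'\to\infty$ which are not dilates of each other. After exchanging them if necessary, $j_n'-j_n\to\infty$ along a subsequence. Theorem~\ref{thm:mono} then gives $\Phi_i[T]\le\Phi_{i'}[T']$ for all $i,i'$. In particular their intervals are disjoint. Hence, up to dilations, only countably many members of $\cS$ are not cones of this kind, and together they contribute a null set of directions. The cones have totally ordered functions $\Phi_m$ and bounded mass. By Lemma~\ref{lem:atoms} they contribute a null set as well.
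\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lossless} a)]
Fix $K$ and pass to the subsequence of Lemma~\ref{lem:null}; the limit $E$ is unchanged. Let $g\in\cC_0^\infty(S^2\setminus Z_K)$, and write $r=|x|$. By \eqref{eq:regular} and compactness, the integral of $|E_n|^4$ over $\{R<r<2R,\ \hat x\in\supp g\}$ is at most $C_g$ for large $n$ and large $R\le K/(2\de_n)$. By \eqref{eq:MC} and the Cauchy--Schwarz inequality, the integral of $|E_n|^3/r$ over this set is at most $C_gR^{-1/2}$. On $\{r>K/(2\de_n)\}$ we use $|E_n|^3\le CW_n$ and \eqref{eq:total}. For large $n$ and $R$ this gives
\begin{equation}\label{eq:tail}
\int_{r>R}|g(\hat x)|\,\frac{|E_n|^3}r\,dx\le C_gR^{-1/2}+\frac CK|g|_\infty ,
\end{equation}
where $C$ does not depend on $K$ or $g$.

Let $k_n$ be the root of $k_n^2=1+i\de_n$ with $\Im k_n>0$, so that $k_n\to1$. In $\Om$,
\begin{equation}\label{eq:helm}
(\Delta+k_n^2)H_n=i\curlop f(E_n).
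\end{equation}
Let $w\in\cC_0^\infty(0,\infty)$ and $\zeta(s)=\int_0^sw$. Define
\[
\Psi=\zeta(r/R)\,\frac{e^{ik_nr}}r\Big(g(\hat x)+\frac{\Delta_{S^2}g(\hat x)}{2ik_nr}\Big).
\]
This function decays exponentially and vanishes for $r\le c_wR$. Uniformly in $n$,
\[
(\Delta+k_n^2)\Psi=\frac{2ik_n}R\,w(r/R)\,g(\hat x)\frac{e^{ik_nr}}r+O(r^{-3}),\qquad|\nabla\Psi|\le C_w\frac{|g(\hat x)|}r+O(r^{-2}).
\]
We test \eqref{eq:helm} with $\Psi$. By \eqref{eq:MC} both $O$-terms contribute $O(1/R)$. Put $H^R(x)=Re^{iR|x|}H(Rx)$. Using \eqref{eq:tail} and letting $n\to\infty$ we obtain
\[
\limsup_{R\to\infty}\Big|\int w(|x|)\,\frac{g(\hat x)}{|x|}\,H^R(x)\,dx\Big|\le\frac{C_w}K|g|_\infty .
\]

Let $h$ be any weak limit point of $H^R$ in $L^2_{loc}$, and put $h_w(\om)=\int_0^\infty w(s)h(s\om)\,s\,ds$. Then $h_w\in L^2(S^2)$. Since $Z_K$ is a closed null set, the last inequality gives $\|h_w\|_{L^1(S^2)}\le C_w/K$. But $K$ is arbitrary, so $h_w=0$ for every $w$. Thus $H^R\rightharpoonup0$.

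Finally $E=i\curlop H-f(E)$ in $\Om$. With the same notation for the other fields,
\[
E^R=\hat x\times H^R+iR^{-1}\curlop H^R-f(E)^R\qquad\text{for }|x|>\La/R .
\]
By \eqref{eq:MC} the last term tends to $0$ in $L^1_{loc}$. Since $E^R$ is bounded in $L^2_{loc}$, we get $E^R\rightharpoonup0$. This proves \eqref{eq:RC}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lossless} b)]
Here $G=0$ in $\Om$, and all large $j$ are admissible for $(T/\theta,W/\theta)$ with a common $\Theta$. By Theorem~\ref{thm:mono} the bounded sequence $\Phi_j$ converges to some function $\Phi$. By Lemma~\ref{lem:pos} and \eqref{eq:defect}, every limit point of $\theta^{-1}4^jT(2^j\cdot)$ is a cone with $\Phi_m=\Phi$. An even measure on the sphere is determined by its transform \eqref{eq:cos}; see \cite[Section 3.5]{Schneider}. Therefore
\[
Z=\big\{\om\in S^2:\ m(\{\om,-\om\})\ge\tfrac1{16}\big\}
\]
does not depend on the limit point. It has at most $32\,m(S^2)$ elements, and $m(S^2)$ is bounded by \eqref{eq:MC}.

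Now repeat the proof of the claim in Lemma~\ref{lem:null} with $E_n=E$ and $\de_n=0$. It shows that a direction which is not regular is an atom of mass at least $1/16$ for one of these cones. So every $\om\notin Z$ is regular, and \eqref{eq:beams} follows by covering $\Gamma$ with finitely many caps.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} L. Ambrosio, H. M. Soner: {\em A measure theoretic approach to higher codimension mean curvature flows}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) {\bf 25} (1997), 27--49.

\bibitem{AZ} Y. M. Assylbekov, T. Zhou: {\em Direct and inverse problems for the nonlinear time-harmonic Maxwell equations in Kerr-type media}, arXiv:1709.07767.

\bibitem{BDPR} T. Bartsch, T. Dohnal, M. Plum, W. Reichel: {\em Ground states of a nonlinear curl-curl problem in cylindrically symmetric media}, Nonlinear Differ. Equ. Appl. {\bf 23} (2016), Art. 52.

\bibitem{BM1} T. Bartsch, J. Mederski: {\em Ground and bound state solutions of semilinear time-harmonic Maxwell equations in a bounded domain}, Arch. Ration. Mech. Anal. {\bf 215} (2015), 283--306.

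\bibitem{BM2} T. Bartsch, J. Mederski: {\em Nonlinear time-harmonic Maxwell equations in an anisotropic bounded medium}, J. Funct. Anal. {\bf 272} (2017), 4304--4333.

\bibitem{BMS} T. Bartsch, J. Mederski: {\em Nonlinear time-harmonic Maxwell equations in domains}, J. Fixed Point Theory Appl. {\bf 19} (2017), 959--986.

\bibitem{BFT} G. Baruch, G. Fibich, S. Tsynkov: {\em A high-order numerical method for the nonlinear Helmholtz equation in multidimensional layered media}, J. Comput. Phys. {\bf 228} (2009), 3789--3815.

\bibitem{Boyd} R. W. Boyd: {\em Nonlinear Optics}, 3rd ed., Academic Press 2008.

\bibitem{CEW} H. Chen, G. Ev\'equoz, T. Weth: {\em Complex solutions and stationary scattering for the nonlinear Helmholtz equation}, SIAM J. Math. Anal. {\bf 53} (2021), 2349--2372.

\bibitem{FIT} G. Fibich, B. Ilan, S. Tsynkov: {\em Backscattering and nonparaxiality arrest collapse of damped nonlinear waves}, SIAM J. Appl. Math. {\bf 63} (2003), 1718--1736.

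\bibitem{GHSZ} J. Gell-Redman, A. Hassell, J. Shapiro, J. Zhang: {\em Existence and asymptotics of nonlinear Helmholtz eigenfunctions}, SIAM J. Math. Anal. {\bf 52} (2020), 6180--6221.

\bibitem{Graf} G. M. Graf: {\em Asymptotic completeness for $N$-body short-range quantum systems: a new proof}, Comm. Math. Phys. {\bf 132} (1990), 73--101.

\bibitem{GL} S. Graf, H. Luschgy: {\em Foundations of Quantization for Probability Distributions}, Lecture Notes in Math. {\bf 1730}, Springer 2000.

\bibitem{Gut} S. Guti\'errez: {\em Non trivial $L^q$ solutions to the Ginzburg--Landau equation}, Math. Ann. {\bf 328} (2004), 1--25.

\bibitem{Kelley} P. L. Kelley: {\em Self-focusing of optical beams}, Phys. Rev. Lett. {\bf 15} (1965), 1005--1008.

\bibitem{KRS} C. E. Kenig, A. Ruiz, C. D. Sogge: {\em Uniform Sobolev inequalities and unique continuation for second order constant coefficient differential operators}, Duke Math. J. {\bf 55} (1987), 329--347.

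\bibitem{Man1} R. Mandel: {\em Uncountably many solutions for nonlinear Helmholtz and curl-curl equations}, Adv. Nonlinear Stud. {\bf 19} (2019), 569--593.

\bibitem{Man2} R. Mandel: {\em Dual variational methods for time-harmonic nonlinear Maxwell's equations}, arXiv:2505.00992.

\bibitem{Med} J. Mederski: {\em Ground states of time-harmonic semilinear Maxwell equations in $\R^3$ with vanishing permittivity}, Arch. Ration. Mech. Anal. {\bf 218} (2015), 825--861.

\bibitem{MR} J. Mederski, W. Reichel: {\em Travelling waves for Maxwell's equations in nonlinear and nonsymmetric media}, Nonlinear Differ. Equ. Appl. {\bf 30} (2023), Art. 22.

\bibitem{MSS} J. Mederski, J. Schino, A. Szulkin: {\em Multiple solutions to a nonlinear curl-curl problem in $\R^3$}, Arch. Ration. Mech. Anal. {\bf 236} (2020), 253--288.

\bibitem{PV} B. Perthame, L. Vega: {\em Morrey--Campanato estimates for Helmholtz equations}, J. Funct. Anal. {\bf 164} (1999), 340--355.

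\bibitem{Schneider} R. Schneider: {\em Convex Bodies: The Brunn--Minkowski Theory}, 2nd ed., Cambridge University Press 2014.

\bibitem{Simon} L. Simon: {\em Lectures on Geometric Measure Theory}, Australian National University, Canberra 1983.

\bibitem{Stuart} C. A. Stuart: {\em Self-trapping of an electromagnetic field and bifurcation from the essential spectrum}, Arch. Ration. Mech. Anal. {\bf 113} (1991), 65--96.

\end{thebibliography}
\end{document}
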